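\documentclass[11pt,a4paper]{amsart}
\usepackage[margin=2.3cm]{geometry}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{nn}[thm]{Notation}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{ex}[thm]{Example}
\newtheorem{obs}[thm]{Observation}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Mb}{\overline{\mathcal{M}}}
\newcommand{\CM}{\mathcal{C}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ii}{\mathrm{i}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\Hilb}{Hilb}

\begin{document}

\title{FJRW Theory in All Genera and Calogero--Moser Spaces}
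\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a closed formula for the FJRW invariants of the Landau--Ginzburg model $(x^r+y^s,\Z/r\times\Z/s)$ in every genus, with arbitrary descendents and one Hodge class. Their generating functions are oscillatory integrals of $\tr(X^r+Y^s)$ over Calogero--Moser spaces, with the coupling constant as genus parameter. For $r=s=2$ this is the ELSV formula. The same statement holds for chain and loop polynomials. After finitely many terms are added to the potential, it holds for every homogeneous cohomological field theory whose genus zero part comes from a quasi-homogeneous plane curve singularity.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}

Fan, Jarvis and Ruan \cite{FJR} attach a cohomological field theory (CohFT) to a quasi-homogeneous polynomial and a group of its symmetries. The intersection numbers of this theory are the FJRW invariants, and mirror symmetry relates them to oscillatory integrals. In genus zero this relation is well understood. For $x^r+y^s$, Gross, Kelly and Tessler \cite{GKT} gave it a very direct form. They deform the polynomial to a generating function $W^\nu$ of open invariants, and show that the integrals
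\begin{equation}\label{eq:GKT}
\int_\gamma e^{W^\nu/\hbar}\,dx\wedge dy
\end{equation}
generate all the closed descendent invariants of genus zero.

In higher genus the known mirror theorem \cite{HLSW} is much less direct. It identifies the invariants with a limit of Givental's sums over graphs, which are defined only after the mirror has been deformed to a Morse function. Closed formulas in all genera, such as Kontsevich's integral, have been found for simple singularities, where an integrable hierarchy is available. The polynomial $x^r+y^s$ is simple only when $\frac1r+\frac1s>\frac12$.

We show that for all $r$ and $s$ the invariants of every genus are given by explicit oscillatory integrals. One replaces $x$ and $y$ in \eqref{eq:GKT} by matrices which almost commute. The main points are the following.
\begin{itemize}
\item The integrals are taken over the Calogero--Moser space of $k$ particles, and the potential is $\tr(X^r+Y^s)$. There is no mirror map and there are no correction terms.
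\item A cycle on which the particles form $n$ clusters computes the invariants with $n$ markings. The sizes of the clusters record the descendents, and the coupling constant records the genus (Theorem \ref{thm:fermat}).
\item The formula holds for all invertible polynomials in two variables. For the other quasi-homogeneous ones the potential needs finitely many corrections (Theorem \ref{thm:main}).
\item The resulting genus expansions are entire functions and satisfy linear differential equations (Corollary \ref{cor:main}).
\end{itemize}

\subsection{The $A$-model invariants}

Let $c^r_g(a_1,\dots,a_n)\in H^*(\Mb_{g,n})$, for $0\le a_j\le r-2$, be Witten's $r$-spin class, normalized to be a CohFT as in \cite{PPZ}. The FJRW theory of $(x^r+y^s,\Z/r\times\Z/s)$ is given by the products $c^r_g\,c^s_g$. Write
\[
\Lambda_g(\hbar)=\hbar^g-\lambda_1\hbar^{g-1}+\dots+(-1)^g\lambda_g .
\]
Fix twists $(a_j,b_j)$ and positive integers $\mu_j$, for $j\in[n]=\{1,\dots,n\}$. For non-empty $J\subseteq[n]$ set
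\begin{equation}\label{eq:HJ}
\mathcal H_J=\sum_{g\ge0}(-rs\,\eps^2)^{g-1+|J|}\int_{\Mb_{g,J}}\frac{\Lambda_g(1)\;c^r_g\big((a_j)_{j\in J}\big)\;c^s_g\big((b_j)_{j\in J}\big)}{\prod_{j\in J}(1-\mu_j\psi_j)} .
\end{equation}
For any CohFT $\Omega$ with pairing $\eta$ we use the usual unstable conventions
\[
\int_{\Mb_{0,1}}\frac{\Omega(\phi)}{1-\mu\psi}=\frac{\eta(\phi,1)}{\mu^2},\qquad
\int_{\Mb_{0,2}}\frac{\Omega(\phi,\phi')}{(1-\mu\psi_1)(1-\mu'\psi_2)}=\frac{\eta(\phi,\phi')}{\mu+\mu'} .
\]
Each stable integral in \eqref{eq:HJ} is a polynomial in the $\mu_j$. Up to sign, its coefficients are the descendent invariants and the descendent invariants with one class $\lambda_i$.

\subsection{The $B$-model}

Let $X,Y$ be $k\times k$ matrices, $v$ a column vector and $w$ a row vector. Set
\begin{equation}\label{eq:CM}
\CM_k(\eps)=\big\{(X,Y,v,w)\ \big|\ [X,Y]+vw+\eps\,\mathrm{Id}=0,\ \ \C\langle X,Y\rangle v=\C^k\big\}\big/GL_k .
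\end{equation}
This is a smooth variety of dimension $2k$, with symplectic form $\omega=\tr(dX\wedge dY+dv\wedge dw)$. For $\eps\ne0$ it is the Calogero--Moser space \cite{Wilson}. For $\eps=0$ it is the Hilbert scheme $\Hilb^k(\C^2)$.

Let $W(x,y)$ be a quasi-homogeneous polynomial with an isolated singularity. Suppose given $\gamma_1,\dots,\gamma_n\in H_2(\C^2,\re W\ll0;\C)$, and let $k=\mu_1+\dots+\mu_n$. Nakajima's creation operators produce a $2k$-cycle in $\Hilb^k(\C^2)$. If the $\gamma_j$ are disjoint, it consists of the subschemes which have one point of length $\mu_j$ on each $\gamma_j$. It deforms to a cycle
\[
\Gamma_\eps(\mu,\gamma)\subset\CM_k(\eps)
\]
on which $e^{\tr W(X,Y)}$ decays exponentially; see \S\ref{subsec:cycles}. For $W=-x^r-y^s$, let $\Xi_{a,b}$ be the good basis of cycles used in \cite{GKT}. It is determined by
\[
\int_{\Xi_{a,b}}x^{a'}y^{b'}e^{-x^r-y^s}dx\wedge dy=\delta_{aa'}\delta_{bb'},\qquad 0\le a,a'\le r-2,\quad 0\le b,b'\le s-2 .
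\]

\subsection{The mirror theorem}

Below, $\sum_{\mathcal J}$ denotes the sum over all set partitions $\mathcal J$ of $[n]$.

\begin{thm}[All-genus mirror symmetry for $x^r+y^s$]\label{thm:fermat}
Let $r,s\ge2$ and $\gamma_j=\Xi_{r-2-a_j,\,s-2-b_j}$. Then
\[
\frac{1}{(2\pi\ii\,\eps)^{k-n}}\int_{\Gamma_\eps(\mu,\gamma)}e^{-\tr(X^r+Y^s)}\,\frac{\omega^k}{k!}
=\prod_{j=1}^n\frac{\mu_j^{\,\mu_j+\frac{a_j+1}{r}+\frac{b_j+1}{s}}}{\mu_j!}\ \sum_{\mathcal J}\ \prod_{J\in\mathcal J}\mathcal H_J .
\]
\end{thm}

This is a special case of a theorem about any quasi-homogeneous $W$ with an isolated singularity. Let $q_1,q_2\le\frac12$ be the weights of $x$ and $y$, and give $\eps$ the weight $q_1+q_2$. By a \emph{Saito--Givental theory} of $W$ we mean a homogeneous CohFT $\Omega$ on $\Jac(W)$ whose genus zero part is Saito's Frobenius structure for a good basis $\{\phi_\alpha\}$ (Definition \ref{def:SG}). Define $\Pi_\gamma(z)\in\Jac(W)$ by
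\[
\eta\big(\Pi_\gamma(z),\phi_\alpha\big)=\frac1{2\pi\ii z}\int_\gamma\phi_\alpha\,e^{W/z}\,dx\wedge dy .
\]
Let $\tr W(X,Y)$ be the trace of the symmetrized polynomial. Recall that $W$ is \emph{invertible} if, up to non-zero coefficients, it is $x^r+y^s$, $x^ry+y^s$ or $x^ry+xy^s$ with $r,s\ge2$. For these the order of the factors does not affect the trace.

\begin{thm}\label{thm:main}
Let $\Omega$ be a Saito--Givental theory of $W$, and let $k\ge1$. There is a polynomial $\Phi$ in $\eps$ and in traces of words in $X,Y$, of weight $1$ and congruent to $\tr W(X,Y)$ modulo $\eps^2$, such that for all $\mu$ of sum $k$ and all $\gamma$,
\begin{multline}\label{eq:main}
\frac1{(2\pi\ii)^k}\int_{\Gamma_\eps(\mu,\gamma)}e^{\Phi}\,\frac{\omega^k}{k!}\\
=\eps^{k-n}\prod_{j=1}^n\frac{\mu_j^{\mu_j+1}}{\mu_j!}\ \sum_{\mathcal J}\prod_{J\in\mathcal J}\ \sum_{g\ge0}\eps^{2g-2+2|J|}\int_{\Mb_{g,J}}\frac{\Lambda_g(1)\,\Omega_{g,J}\big(\bigotimes_{j\in J}\Pi_{\gamma_j}(1/\mu_j)\big)}{\prod_{j\in J}(1-\mu_j\psi_j)} .
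\end{multline}
If $W$ is invertible and the good basis consists of monomials, then \eqref{eq:main} holds with $\Phi=\tr W(X,Y)$.
\end{thm}

He, Li, Shen and Webb \cite{HLSW} prove that if an invertible polynomial has no variable of weight $\frac12$, then the genus zero FJRW theory for its maximal group is Saito's structure for the transposed polynomial and a monomial good basis. So the last statement of Theorem \ref{thm:main} computes all these FJRW theories in two variables.

\begin{cor}\label{cor:main}
Every descendent invariant of $\Omega$, in any genus and with at most one class $\lambda_i$, is determined by finitely many Taylor coefficients of the integrals \eqref{eq:main}. For fixed $\mu$ and fixed insertions, each sum over $g$ in \eqref{eq:HJ} or \eqref{eq:main} is an entire function of $\eps$, and satisfies a linear differential equation with polynomial coefficients.
\end{cor}

\begin{rmk}
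(1) For $r=s=2$ the integral localizes to a sum over the partitions of $k$. This sum is Frobenius's formula for simple Hurwitz numbers, so Theorem \ref{thm:fermat} becomes the ELSV formula \cite{ELSV}. For $s=2$ it is an ELSV formula for Witten's $r$-spin class.

(2) For $k=1$ the integral is \eqref{eq:GKT} with the undeformed potential. In \cite{GKT} markings are added by deforming the potential, and here they are added as further clusters. We do not construct open invariants of higher genus, and we prove nothing about three or more variables.
\end{rmk}

\subsection{Outline of the proof}

We perturb $W$ by a linear function, restore the parameter $\hbar$, and expand both sides of \eqref{eq:main} as $\hbar\to0$. Each expansion is a central element in the group algebra of a product of symmetric groups. The main work is to show that on each side the logarithm of this element has at most a simple pole in $\hbar$. On the $A$-side this comes from the Virasoro constraints for $\mathbb P^1$ relative to two points (\S\ref{sec:A}). On the $B$-side it comes from stationary phase on Calogero--Moser space (\S\ref{sec:B}).

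It follows that the first discrepancy between the two sides grows at most like $\hbar^{-1}$. For an invertible polynomial, the symmetries of $W$ allow only the powers $\hbar^{-m}$ with $m\ge2$. So the discrepancy vanishes by Liouville's theorem (\S\ref{sec:proof}).

\subsection{Context and earlier work}

The starting point of this paper is \cite{GKT}; see \cite{GKT2} for a survey. The all-genus mirror theorem of \cite{HLSW} rests on Givental's formula \cite{Givental} and Teleman's classification \cite{Teleman}, and we use all three results.

For simple singularities several closed formulas are known. They include Kontsevich's integral \cite{Kontsevich} and its $r$-spin form \cite{BCEG}, the formulas of Br\'ezin and Hikami \cite{BH}, the type $D$ matrix model of Alexandrov and Milanov \cite{AM}, and the multi-point formulas of Bertola, Dubrovin and Yang \cite{BDY}. Gu\'er\'e \cite{Guere} computes in all genera the product of the FJRW class with $\lambda_g$ for chain polynomials. We know of no earlier integral formula for the all-genus descendent invariants of a non-simple singularity. Zvonkine's $r$-ELSV formula \cite{SSZ} concerns Chiodo's class, and is a different statement from our case $s=2$.

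Several ideas in the proof come from elsewhere. That maps of degree $k$ to the product of a surface and a curve should be governed by $\Hilb^k$ is due to Okounkov and Pandharipande \cite{OPHilb}. We use this only as a guide, with the Landau--Ginzburg model in place of the surface. The localization in \S\ref{sec:A} is that of Graber and Vakil \cite{GV}, and its extension to descendents of the identity follows \cite{OPVir}. The relation between Nakajima's cycles and characters is due to Vasserot \cite{Vasserot}. The filtration of the group algebra in \S\ref{sec:proof} is the one used in \cite{LS,Vasserot} to describe $H^*(\Hilb^k(\C^2))$.

\section{Calogero--Moser spaces and their cycles}

\subsection{The spaces}

We use the following standard facts \cite{Nakajima,Wilson}. The spaces \eqref{eq:CM} are the fibres of a smooth morphism $\eps:\CM_k\to\C$. The map from $\CM_k$ to its affine quotient is proper. On the zero fibre $w=0$, and this map is the Hilbert--Chow morphism. The group $SL_2$ acts linearly on $(X,Y)$ and preserves $\eps$ and $\omega$. Splitting off the scalar parts $(x,y)$ of the matrices gives
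\[
\CM_k=\C^2\times\CM_k^\circ,\qquad \omega=k\,dx\wedge dy+\omega^\circ,
\]
where $\CM_k^\circ$ is the locus $\tr X=\tr Y=0$.

\begin{nn}
A \emph{polynomial function} on $\CM_k$ is a polynomial in $\eps$ and in traces of words in $X,Y$. Every symmetric polynomial in $k$ points of $\C^2$ is the restriction to $\CM_k(0)$ of a polynomial function. We use two gradings:
\[
\deg(X,Y,\eps,\hbar)=(1,1,2,2),\qquad \wt(X,Y,\eps,\hbar)=(q_1,q_2,q_1+q_2,1).
\]
For $\eps\neq0$, the transposition $\iota(X,Y,v,w)=(X^T,Y^T,w^T,-v^T)$ is a symplectic isomorphism $\CM_k(\eps)\to\CM_k(-\eps)$. It acts on polynomial functions by reversing words and changing the sign of $\eps$. In particular it fixes $\tr W$, and it does not change the restriction of a function to $\CM_k(0)$.
\end{nn}

\begin{obs}[Block sums]\label{obs:block}
Take points $(X_i,Y_i,v_i,w_i)\in\CM_{k_i}(\eps)$ such that the $X_i$ have pairwise disjoint spectra. Put $X=\bigoplus X_i$, $v=(v_i)$ and $w=(w_i)$. Let $Y$ have diagonal blocks $Y_i$, and off-diagonal blocks the unique solutions of
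\[
X_iY_{ij}-Y_{ij}X_j=-v_iw_j .
\]
This is a point of $\CM_{\sum k_i}(\eps)$. Since $X$ is block diagonal, $\omega$ pulls back to the sum of the forms on the factors. If the spectra are confined to disjoint discs, the construction is an open embedding, with inverse given by the spectral decomposition of $X$. It commutes with $\iota$, and for $\eps=0$ it is the disjoint union of subschemes.
\end{obs}

Let $Z_m\subset\CM_m^\circ(0)$ be the punctual Hilbert scheme. It is projective and irreducible of dimension $m-1$ \cite{Briancon}, and its inclusion is a homotopy equivalence. The family $\CM_m^\circ\to\C$ is topologically trivial, so $Z_m$ deforms to a compact cycle $Z_m(\eps)$ which spans $H_{2m-2}(\CM^\circ_m(\eps))$. We may take $Z_m(\eps)$ to be the dilation of $Z_m(1)$ by $\sqrt\eps$.

\begin{lemma}\label{lem:volume}
$\displaystyle\int_{Z_m(\eps)}\frac{(\omega^\circ)^{m-1}}{(m-1)!}=(2\pi\ii\,\eps)^{m-1}\frac{m^{m-1}}{m!}$.
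\end{lemma}

\begin{proof}
The form $\vartheta=\tr(Y\,dX)+w\,dv$ satisfies $d\vartheta=-\omega$. On the vector field generated by $\xi\in\mathfrak{gl}_k$ it takes the value $-\eps\tr\xi$. So $d+\vartheta/\eps$ is a connection on the determinant $\mathcal O(1)$ of the tautological bundle, and $[\omega]=2\pi\ii\,\eps\,c_1(\mathcal O(1))$. By \cite{Haiman}, $h^0(Z_m,\mathcal O(l))=\frac1{lm+1}\binom{lm+m}{m}$. The leading term of this polynomial is $l^{m-1}m^{m-1}/m!$.
\end{proof}

\subsection{Decaying cycles}\label{subsec:cycles}

Let $\mathbb R_{>0}$ act on $\CM_k$ by the weights $\wt$. Choose a proper function $\varrho:\CM_k\to\mathbb R_{\ge0}$ of weight $1$ which is smooth where it is positive, and a metric which is conical at infinity. Fix $\hbar\in\C^*$.

\begin{definition}
A locally finite chain in $\CM_k(\eps)$ is \emph{decaying} if it has polynomial volume growth and if $\re(\tr W/\hbar)\le C-C'\varrho$ on its support, for some $C,C'>0$.
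\end{definition}

The space $\mathbb H_\hbar=H_2(\C^2,\re W/\hbar\ll0;\C)$ has dimension $\dim\Jac(W)$. Its classes, and the homologies between them, can be represented by decaying chains which are conical at infinity. For $\gamma_j\in\mathbb H_\hbar$ put
\[
\Gamma_0(\mu,\gamma)=\mathfrak q_{\mu_1}(\gamma_1)\cdots\mathfrak q_{\mu_n}(\gamma_n)\cdot1 .
\]
Here $\mathfrak q_m(\gamma)$ is Nakajima's operator on Borel--Moore homology \cite[Chapter 8]{Nakajima}, given by the correspondence which adds length $m$ at one point of $\gamma$. The class $\Gamma_0(\mu,\gamma)$ is supported on the subschemes whose $0$-cycle is $\sum\mu_jz_j$ with $z_j\in\gamma_j$, so it is a decaying cycle. Up to decaying boundaries it is multilinear in the classes $\gamma_j$, and symmetric in the pairs $(\mu_j,\gamma_j)$. The construction is local on $\C^2$.

\begin{lemma}\label{lem:transport}
The cycle $\Gamma_0(\mu,\gamma)$ extends to a continuous family of decaying cycles $\Gamma_\eps(\mu,\gamma)\subset\CM_k(\eps)$. Let $f$ and $\Phi$ be polynomial functions, where all terms of $\Phi-\tr W$ have weight less than $1$ in $X,Y$. Then $\int_{\Gamma_\eps(\mu,\gamma)}fe^{\Phi/\hbar}\omega^k$ converges and does not depend on the choice of family. It is entire in $\eps$, and holomorphic in $\hbar$ and in the coefficients of $\Phi-\tr W$.
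\end{lemma}

\begin{proof}
The zero fibre of the submersion $\eps$ is preserved by the scaling, whose orbits are transverse to the compact set $\{\varrho=1\}$. So $\eps$ is a submersion on $\{\varrho=1\}$ over a small disc. Over this disc choose an Ehresmann connection which, on $\{\varrho\ge1\}$, is invariant under scaling and tangent to the level sets of $\varrho$. Parallel transport there preserves $\varrho$, distorts volumes by a bounded factor, and changes $\tr W$ by $O(\varrho^{1-q_1-q_2})$. Hence it preserves decaying chains. Scaling extends the construction from the disc to all $\eps$. Since $\Phi-\tr W=o(\varrho)$ on each fibre, the integrand decays exponentially. The remaining claims follow from Stokes's theorem.
\end{proof}

\section{The two generating series}

\subsection{Saito--Givental theories}

Let $\{\phi_\alpha\}$, with $\phi_0=1$, be quasi-homogeneous polynomials such that the forms $\phi_\alpha\,dx\wedge dy$ are a good basis of the Brieskorn lattice of $W$. This choice determines a Frobenius structure on $\Jac(W)$ \cite{Saito,LLSS}. We normalize its pairing by
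\[
\eta(f,f')=-\operatorname{Res}\frac{ff'\,dx\wedge dy}{\partial_xW\cdot\partial_yW}.
\]

\begin{definition}\label{def:SG}
A \emph{Saito--Givental theory} of $W$ is a CohFT $\Omega$ on $\Jac(W)$, with unit $1$, whose genus zero potential is that of such a Frobenius structure, and such that $\Omega_{g,n}(\phi_{\alpha_1},\dots,\phi_{\alpha_n})$ has complex degree $(2-2q_1-2q_2)(g-1)+\sum\wt\phi_{\alpha_j}$.
\end{definition}

Multiplying $\Omega_{g,n}$ by the $(g-1)$st power of a constant rescales the pairing, so the normalization of $\eta$ is no restriction.

For $c\in\C^2$ put $W_c=W+c_1x+c_2y$, and give $c_i$ the weight $1-q_i>0$. Let $\tau(c)$ be the flat coordinates of $W_c$. Let $\zeta_\alpha(c,z)\,dx\wedge dy$ be the flat extension of the good basis to the Brieskorn lattice of $W_c$. These are homogeneous in variables of positive weight. Hence they are polynomial in $c$ and $z$, we have $\zeta_0=1$, and $\tau(c)$ involves only those $\phi_\alpha$ of weight less than $1$. The shift $\Omega^c$ of $\Omega$ to the point $\tau(c)$ is therefore a finite sum in each $H^*(\Mb_{g,n})$, and is polynomial in $c$. Define $\Pi^c_\gamma(z)$ by
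\[
\eta\big(\Pi^c_\gamma(z),\phi_\alpha\big)=\frac1{2\pi\ii z}\int_\gamma\zeta_\alpha(c,z)\,e^{W_c/z}\,dx\wedge dy .
\]

\begin{nn}\label{nn:morse}
Call $c$ \emph{generic} if $W_c$ is a Morse function with distinct critical values. This holds on a dense open set, because the gradient of a critical value with respect to $c$ is the critical point. For generic $c$, let $\xi_i$ be the critical points and $u_i$ the critical values.

Fix a generic angle $\theta$, and let $\Delta_i$ be the Lefschetz thimble of $\xi_i$ for $\arg\hbar=\theta$. We choose affine coordinates at $\xi_i$ which preserve $dx\wedge dy$, and adjust $\Delta_i$ slightly, so that near $\xi_i$
\[
W_c=u_i+\delta_i\,xy+\text{(higher terms)},\qquad \Delta_i=\{y=-e^{\ii\theta}\bar x/\delta_i\},
\]
with the orientation given by $x$. We may also assume that $\Delta_i$ is conical at infinity, that it contains no other critical point, and that $e^{-\ii\theta}(W_c-u_i)$ maps $\Delta_i\setminus\xi_i$ into a narrow open sector about the negative real axis. All asymptotic expansions below are for $\hbar\to0$ with $|\arg\hbar-\theta|\le\pi/4$.
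\end{nn}

For generic $c$ the theory $\Omega^c$ is semisimple. Let $\tilde e_i$ be $\delta_i$ times the idempotent of $\xi_i$. The $\tilde e_i$ are orthonormal, and
\begin{equation}\label{eq:R}
\Pi^c_{\Delta_i}(z)\sim e^{u_i/z}R(z)\,\tilde e_i,\qquad R(z)=1+O(z),\qquad R(z)R(-z)^*=1,
\end{equation}
where $R$ is the homogeneous $R$-matrix of the Frobenius structure \cite{Givental}. We use Teleman's theorem \cite{Teleman} in the form given in \cite{PPZ}. It states that $\Omega^c_{g,n}$ is a sum over stable graphs, with vertices coloured by the indices $i$, and with the following weights:
\begin{equation}\label{eq:givental}
\begin{aligned}
&\text{a vertex of colour $i$, genus $g$ and valence $m$:}&&\delta_i^{\,2g-2+m},\\
&\text{a leg:}&&R^{-1}(\psi),\\
&\text{an edge:}&&E(\psi,\psi')=\frac{1-R^{-1}(\psi)R^{-1}(\psi')^*}{\psi+\psi'},\\
&\text{an extra leg, which is then forgotten:}&&T(\psi)=\psi\big(1-R^{-1}(\psi)\big)\phi_0 .
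\end{aligned}
\end{equation}

\subsection{The series $A$ and $B$}

Fix $k$. A \emph{potential} is an $\iota$-invariant polynomial function $\Phi_c$ on $\CM_k$, depending polynomially on $c$, which has weight $1$ and is congruent to $\tr W_c$ modulo $\eps^2$. Put
\[
\beta=\eps/\hbar,\qquad b_\mu=\prod_j\frac{\mu_j^{\mu_j-1}}{\mu_j!},\qquad [f]_{m,\gamma}=\frac m{2\pi\ii\hbar}\int_\gamma f\,e^{mW_c/\hbar}\,dx\wedge dy .
\]
For $\gamma_j\in\mathbb H_\hbar$ define the following power series in $\beta$:
\begin{align}
A(\mu,\gamma)&=\beta^{k-n}\prod_{j}\frac{\mu_j^{\mu_j+1}}{\mu_j!}\sum_{\mathcal J}\prod_{J\in\mathcal J}\sum_{g\ge0}\beta^{2g-2+2|J|}\int_{\Mb_{g,J}}\frac{\Lambda_g(1)\,\hbar^{\deg_\C}\Omega^c_{g,J}\big(\bigotimes_{j\in J}\Pi^c_{\gamma_j}(\hbar/\mu_j)\big)}{\prod_{j\in J}(1-\mu_j\psi_j)},\label{eq:A}\\
B(\mu,\gamma)&=\frac1{(2\pi\ii\hbar)^k}\int_{\Gamma_\eps(\mu,\gamma)}e^{\Phi_c/\hbar}\,\frac{\omega^k}{k!}.\label{eq:B}
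\end{align}
Here $\hbar^{\deg_\C}$ multiplies a class of complex degree $d$ by $\hbar^d$. Theorem \ref{thm:main} is the equality $A=B$ at $c=0$ and $\hbar=1$.

Suppose that $c$ is generic and that $\gamma_j=\Delta_{i_j}$ for all $j$. Let $\mu^i$ be the partition formed by the $\mu_j$ with $i_j=i$, and let $k_i$ be its size. Write $\vec\mu=(\mu^i)$ and $\vec k=(k_i)$. We will divide $A$ and $B$ by
\begin{equation}\label{eq:normalization}
\prod_i\big(e^{u_i/\hbar}\delta_i^{-1}\big)^{k_i},
\end{equation}
and replace each coefficient of the result, as a series in $\beta$, by its asymptotic expansion in $\hbar$. Denote the resulting formal series by $\widehat A_{\vec\mu}$ and $\widehat B_{\vec\mu}$.

For a partition $\lambda$, let $\chi_\lambda$ be the irreducible character and $h_\lambda$ the product of the hook lengths. For tuples of partitions we take products.

\begin{definition}\label{def:semiclassical}
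Fix $\vec k$. A family of series $\widehat Z_{\vec\mu}\in\C[[\beta,\hbar]]$ is \emph{semiclassical} if the following hold.
\begin{enumerate}
\item Only the powers $\beta^{k-n+2l}$ with $l\ge0$ occur in $\widehat Z_{\vec\mu}$. The coefficient of $\beta^{k-n}$ is the expansion of $b_\mu\prod_j[1]_{\mu_j,\Delta_{i_j}}$ divided by \eqref{eq:normalization}.
\item There are series $Q_{\vec\lambda}\in\C\,\eps+(\eps,\hbar)^2\,\C[[\eps,\hbar]]$ such that
\[
\widehat Z_{\vec\mu}=\sum_{|\lambda^i|=k_i}\frac{\chi_{\vec\lambda}(\vec\mu)}{h_{\vec\lambda}}\,\exp\big(Q_{\vec\lambda}/\hbar\big).
\]
\end{enumerate}
\end{definition}

The next two sections show that $\widehat A$ and $\widehat B$ are both semiclassical.

\section{The $A$-model}\label{sec:A}

\subsection{The trivial theory}

Take variables $p_1,p_2,\dots$ and $t_0,t_1,\dots$, and write $t(\psi)=\sum t_l\psi^l$ and $z_j=\hbar/\mu_j$. Set
\begin{equation}\label{eq:F}
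F(t,p;\eps)=\sum_{g,n,m}\ \sum_{\mu_1,\dots,\mu_n}\frac{\eps^{2g-2+n+|\mu|}\,\hbar^{n-|\mu|}}{n!\,m!}\;b_\mu\prod_{j=1}^np_{\mu_j}\int_{\Mb_{g,n+m}}\frac{\Lambda_g(\hbar)}{\hbar}\,\frac{\prod_{j>n}t(\psi_j)}{\prod_{j\le n}(z_j-\psi_j)} .
\end{equation}
The unstable terms with $n=0$ are omitted. The others are defined by
\[
\int_{\Mb_{0,1}}\frac1{z-\psi}=z,\qquad\int_{\Mb_{0,2}}\frac{\psi_2^l}{z-\psi_1}=(-z)^l,\qquad\int_{\Mb_{0,2}}\frac1{(z_1-\psi_1)(z_2-\psi_2)}=\frac1{z_1+z_2}.
\]
Let $\mathsf s_\lambda(p)$ be the Schur function written in the power sums $p_m$. Let $\kappa_\lambda$ be the sum of the contents of the boxes of $\lambda$.

\begin{lemma}\label{lem:vertex}
We have
\[
\exp F=\sum_\lambda\frac{\mathsf s_\lambda(p)}{h_\lambda}\exp\big(G_\lambda/\hbar\big),\qquad G_\lambda\in\C[\eps^{\pm1},\hbar][[t]],\qquad G_\lambda|_{t=0}=\kappa_\lambda\eps .
\]
\end{lemma}

\begin{proof}
Fix a degree $d\ge0$. All domain curves in this proof may be disconnected. Let $\C^*$ act on $\mathbb P^1$ with tangent weight $\hbar$ at $0$. Let
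\[
\mathsf C=\sum_{g,\ |\nu|=d}\eps^{2g-2+\ell(\nu)+d}\,\Big\langle\exp\sum_lt_l\tau_l(1)\,\Big|\,\nu\Big\rangle_g\;p_\nu=\sum_{|\lambda|=d}\mathsf C_\lambda\,\mathsf s_\lambda
\]
be the series of equivariant invariants of $\mathbb P^1$ relative to $\infty$. The moduli spaces are proper, and their virtual dimension grows with $g$. So $\mathsf C_\lambda\in\C[\eps^{\pm1},\hbar][[t]]$. At $t=0$ only the unramified cover contributes, so $\mathsf C=p_1^d/d!$ and $\mathsf C_\lambda=1/h_\lambda$ there.

We apply relative virtual localization \cite{GV}, \cite[\S2]{OPVir}. The fixed loci with unexpanded target contribute the part $(\exp F)_d$ of degree $d$. The full formula is
\begin{equation}\label{eq:loc}
\mathsf C=\mathsf S\,(\exp F)_d,
\end{equation}
where $\mathsf S$ is the operator given by the rubber integrals
\[
\mathsf S\,p_\mu=p_\mu+\mathfrak z(\mu)\sum_{g,\nu}\eps^{2g-2+\ell(\mu)+\ell(\nu)}\Big\langle\mu\,\Big|\,\frac{\exp\sum_lt_l\tau_l}{-\hbar-\Psi}\,\Big|\,\nu\Big\rangle^{\sim}_g\,p_\nu .
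\]
Here $\mathfrak z(\mu)=|\mathrm{Aut}(\mu)|\prod\mu_j$, and $\Psi$ is the cotangent class of the target at the relative point with profile $\mu$.

Next we use the rubber calculus \cite[\S1.5]{MP}. In the presence of a marking, $\Psi$ is the divisor on which the target breaks between that relative point and the marking. Together with the identity $\frac{-\hbar}{-\hbar-\Psi}=1+\frac{\Psi}{-\hbar-\Psi}$, this gives
\begin{equation}\label{eq:ode}
-\hbar\,\frac{\partial\mathsf S}{\partial t_l}=\mathsf H_l\,\mathsf S .
\end{equation}
The operator $\mathsf H_l$ is defined by the rubber integrals of $\tau_l\exp\sum t_{l'}\tau_{l'}$ with no $\Psi$, and it does not depend on $\hbar$. We rigidify the rubber at the distinguished marking. This identifies these integrals with the non-equivariant invariants of $\mathbb P^1$ relative to $0$ and $\infty$, with insertions $\tau_l(\mathrm{pt})\exp\sum t_{l'}\tau_{l'}(1)$.

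We claim that every operator defined by such invariants is diagonal in the basis $\mathsf s_\lambda$. For insertions $\tau_l(\mathrm{pt})$ alone this is the Gromov--Witten/Hurwitz correspondence \cite[Theorem 1]{OPVir}. The relative Virasoro constraints \cite[Theorem 3]{OPVir} express an invariant with insertions $\tau_l(1)$ as a linear combination of invariants without them. The coefficients do not depend on $\mu$ and $\nu$, and neither does the power of $\eps$, which is fixed by the dimension constraint. This proves the claim.

At $t=0$ the dilaton equation gives $\partial\mathsf S/\partial t_1=\eps\,\partial\mathsf S/\partial\eps$. By \cite[Theorem 1]{OPVir}, the eigenvalues of $\mathsf H_1$ at $t=0$ are $\kappa_\lambda\eps$. So $\mathsf S|_{t=0}$ is diagonal, with eigenvalues $e^{-\kappa_\lambda\eps/\hbar}$. By \eqref{eq:ode}, $\mathsf S$ is diagonal with eigenvalues $e^{-U_\lambda/\hbar}$, where $U_\lambda\in\C[\eps^{\pm1}][[t]]$ and $U_\lambda|_{t=0}=\kappa_\lambda\eps$. By \eqref{eq:loc}, the lemma holds with $G_\lambda=U_\lambda+\hbar\log(h_\lambda\mathsf C_\lambda)$.
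\end{proof}

\subsection{Semisimple theories}

\begin{prop}\label{prop:A}
The family $\widehat A_{\vec\mu}$ is semiclassical.
\end{prop}

\begin{proof}
The expansions exist by \eqref{eq:R}. Condition (1) is read off from \eqref{eq:A}, since $\zeta_0=1$ gives $\eta(\Pi^c_\gamma(\hbar/m),1)=[1]_{m,\gamma}$.

For condition (2), take one set of variables $p^i$, $t^i$ for each colour. Define $\mathcal F(p)$ by the terms of \eqref{eq:F} with $m=0$, replacing $p_{\mu_j}$ by $p^{i_j}_{\mu_j}$, inserting the class $\Omega^c_{g,n}\big(\bigotimes_jR(z_j)\tilde e_{i_j}\big)$, and summing over the colours. Comparing powers of $\hbar$ with \eqref{eq:A} gives
\[
\exp\big(\mathcal F(p)-\mathcal F(0)\big)=\sum_{\vec\mu}\widehat A_{\vec\mu}\prod_i\frac{p^i_{\mu^i}}{\mathfrak z(\mu^i)} .
\]
So $\widehat A_{\vec\mu}=\sum_{\vec\lambda}\chi_{\vec\lambda}(\vec\mu)\widehat A^{\vec\lambda}$, where $\widehat A^{\vec\lambda}$ is the coefficient of $\prod_i\mathsf s_{\lambda^i}(p^i)$ in this exponential.

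Write $E^{ii'}_{ll'}$ and $T^i_l$ for the coefficients of $E$ and $T$ in the basis $\tilde e_i$. We claim that
\begin{equation}\label{eq:wick}
\exp\mathcal F=\exp\Big(\frac{\hbar\eps^2}2\sum E^{ii'}_{ll'}\frac{\partial^2}{\partial t^i_l\,\partial t^{i'}_{l'}}\Big)\prod_i\exp F\big(\delta_it^i,(\delta_i^{-m}p^i_m)_m;\delta_i\eps\big)\,\bigg|_{t=T}.
\end{equation}
The rescalings by $\delta_i$ produce the vertex weights in \eqref{eq:givental}. On a boundary stratum, $\eps^{2g-2}\Lambda_g(\hbar)/\hbar$ is the product of the same classes over the vertices, times $\hbar\eps^2$ for each edge. The legs and the unstable terms of $\mathcal F$ are accounted for by the identities
\[
\frac{R^{-1}(\psi)R(z)}{z-\psi}=\frac1{z-\psi}+E(\psi,-z),\qquad
\frac{R(z_1)^*R(z_2)}{z_1+z_2}=\frac1{z_1+z_2}+E(-z_1,-z_2),
\]
\[
z\,\eta\big(R(z)\tilde e_i,1\big)=z\,\eta(\tilde e_i,1)+\eta\big(\tilde e_i,T(-z)\big).
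\]
In each identity the last term is the contribution of the unstable vertices of $F$ with $g=0$ and $n=m=1$. This proves \eqref{eq:wick}.

Now take the coefficient of $\prod_i\mathsf s_{\lambda^i}(p^i)$ in \eqref{eq:wick} and apply Lemma \ref{lem:vertex}. The rescaling of the $p^i_m$ gives the factor $\prod\delta_i^{-k_i}$. The exponential of $\mathcal F$ is the generating series before division by this part of \eqref{eq:normalization}, so this factor is to be removed from it to obtain $\widehat A$. By Wick's theorem, $\log(h_{\vec\lambda}\widehat A^{\vec\lambda})$ is a sum over connected graphs, minus the same sum for empty partitions. The vertices are derivatives of the series $G_{\lambda^i}/\hbar$, and each edge carries a factor $\hbar$. A connected graph has at most one more vertex than it has edges. So each term has at most a simple pole in $\hbar$.

Finally, give $t_l$ the degree $2-2l$, so that $F$ and $G_\lambda/\hbar$ are homogeneous of degree $0$. An edge raises the degree by $2(l+l'+1)$. A substitution $t_l=T_l$ raises it by $2(l-1)$, and $T_l=0$ for $l\le1$. So finitely many terms occur in each degree, and the part of degree $0$ is $\beta\sum\delta_i\kappa_{\lambda^i}$. No negative powers of $\eps$ survive, because $\widehat A^{\vec\lambda}\in\C[[\beta,\hbar]]$. This gives (2).
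\end{proof}

\section{The $B$-model}\label{sec:B}

\subsection{The quadratic potential}

Take $W=xy$, and the cycle $\Delta=\{y=-\hbar\bar x\}$ oriented by $x$. Then $\int_\Delta e^{xy/\hbar}dx\wedge dy=2\pi\ii\hbar$. Let $H=\tr XY$. For a partition $\mu$ of $k$ with $n$ parts and a polynomial function $f$, set
\[
I_\mu(f)=\frac1{(2\pi\ii\hbar)^k}\int_{\Gamma_\eps(\mu,(\Delta,\dots,\Delta))}f\,e^{H/\hbar}\,\frac{\omega^k}{k!}.
\]
Let $f_\mu$ be the value of $f|_{\eps=0}$ at the $0$-cycle $\sum\mu_j(x_j,y_j)$.

\begin{lemma}\label{lem:leading}
We have $I_\mu(\iota^*f)(\eps)=(-1)^{k-n}I_\mu(f)(-\eps)$, and
\[
I_\mu(f)=\beta^{k-n}\,b_\mu\int_{\Delta^n}f_\mu\prod_{j=1}^n\frac{\mu_j}{2\pi\ii\hbar}\,e^{\mu_jx_jy_j/\hbar}\,dx_j\wedge dy_j+O(\beta^{k-n+1}).
\]
\end{lemma}

\begin{proof}
After a change of coordinates in $SL_2$, the form $W$ is a multiple of $x^2+y^2$, and $\Delta$ is a product of two real lines. Replace the $n$ copies of $\Delta$ by translates $\Delta^{(j)}$ whose projections to the $x$-plane are distinct parallel lines. For small $\eps$, Observation \ref{obs:block} maps
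\[
\prod_j\big(\Delta^{(j)}\times Z_{\mu_j}(\eps)\big)\subset\prod_j\CM_{\mu_j}(\eps)
\]
to a cycle in $\CM_k(\eps)$. The off-diagonal blocks are bounded on it, so it is decaying. It represents $\Gamma_\eps$, since it does so for $\eps=0$.

As $Z_m(\eps)$ is the dilation of $Z_m(1)$ by $\sqrt\eps$, the function $fe^{H/\hbar}$ on this cycle tends to $f_\mu\prod e^{\mu_jW(x_j,y_j)/\hbar}$ as $\eps\to0$. Lemma \ref{lem:volume} now gives the leading term, and $I_\mu(f)$ is holomorphic in $\eps$. The same lemma shows that $\iota Z_m(\eps)$ is homologous to $(-1)^{m-1}Z_m(-\eps)$. Since block sums commute with $\iota$, the first claim follows.
\end{proof}

\begin{lemma}\label{lem:thimbles}
For $\eps\ne0$, the critical points $\xi_\lambda$ of $H$ on $\CM_k(\eps)$ are non-degenerate and are indexed by the partitions $\lambda$ of $k$. The critical values have the form $\kappa'_\lambda\eps$ with $\kappa'_\lambda\in\C$, and
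\[
I_\mu(f)=\sum_\lambda\frac{\chi_\lambda(\mu)}{h_\lambda}\,e^{\kappa'_\lambda\beta}\,\langle f\rangle_\lambda .
\]
Here $\langle f\rangle_\lambda$ is the expectation of $f$ in the formal stationary phase expansion at $\xi_\lambda$. It lies in $\C[\eps,\hbar]$, and the map $f\mapsto\langle f\rangle_\lambda$ preserves degrees.
\end{lemma}

\begin{proof}
The function $H$ is the complex moment map of the circle action $(X,Y)\mapsto(e^{\ii\varphi}X,e^{-\ii\varphi}Y)$, so its critical points are the fixed points. In $\Hilb^k(\C^2)$ these are the monomial ideals, and the tangent weights are plus and minus the hook lengths. Dilation contracts $\CM_k$ to a compact subset of the zero fibre. Hence the fixed locus in $\CM_k$ is a disjoint union of sections $\xi_\lambda(\eps)$, with the same tangent weights. So the critical points are non-degenerate, and $H(\xi_\lambda(\eps))$ is linear in $\eps$ by homogeneity.

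On $\CM_k(0)$ the function $H$ has no critical point with $\varrho>0$. As in Lemma \ref{lem:transport}, the map $(\eps,H)$ is therefore a submersion on $\{\varrho=1\}$ near its zero fibre. By scaling, the fibres of $H$ on $\CM_k(\eps)$ are transverse to the level sets of $\varrho$ wherever $\varrho\ge C(1+|H|)$. So $H$ is a trivial fibration at infinity, and the usual theory of \cite{Pham} applies. For generic $\arg\beta$, the homology of the pair $(\CM_k(\eps),\re H/\hbar\ll0)$ is concentrated in degree $2k$, with a basis of thimbles $\Delta_\lambda$. The integral over a decaying cycle is the corresponding combination of integrals over thimbles.

We compute this combination for $\Gamma_\eps$. Because the relative homology lies in one degree, it agrees in that degree with the circle-equivariant homology. The thimbles, the cycle $\Delta$, Nakajima's correspondences and the connection of Lemma \ref{lem:transport} can all be taken invariant. We may thus compare classes by restricting their equivariant Poincar\'e duals to the fixed points. Let $u$ be the equivariant parameter. The thimble $\Delta_\lambda$ restricts to $\pm h_\lambda u^k$ at $\xi_\lambda$, and to $0$ at the other fixed points.

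The restriction of $\Gamma_\eps$ does not depend on $\eps$, and $\Delta$ has the same equivariant class in $\C^2$ as a coordinate axis $L$. Vasserot's theorem \cite{Vasserot}, see also \cite[\S\S2--3]{LQW}, identifies $H^{2k}_{S^1}(\Hilb^k(\C^2))$ with the symmetric functions of degree $k$. The class $\prod_j\mathfrak q_{\mu_j}(L)\cdot1$ goes to $p_\mu$, and the class supported at $\xi_\lambda$ with restriction $\pm h_\lambda u^k$ goes to $\mathsf s_\lambda$. Since $p_\mu=\sum\chi_\lambda(\mu)\mathsf s_\lambda$, for suitable labels and orientations of the thimbles we get
\[
\Gamma_\eps(\mu,(\Delta,\dots,\Delta))=\sum_\lambda\chi_\lambda(\mu)\,\Delta_\lambda .
\]

Put $I^\lambda(f)=\sum_\mu\chi_\lambda(\mu)I_\mu(f)/\mathfrak z(\mu)$. For generic $\arg\beta$ this is the integral over $\Delta_\lambda$. Let $f$ be homogeneous. By dilation, $I^\lambda(f)=0$ if $\deg f$ is odd, and $I^\lambda(f)=\hbar^dK(\beta)$ with $K$ entire if $\deg f=2d$. The stationary phase expansion along $\Delta_\lambda$ is uniform in sectors, and finitely many of these sectors cover all directions. It gives $K(\beta)e^{-\kappa'_\lambda\beta}=O(|\beta|^d)$ as $\beta\to\infty$. By Liouville's theorem this function is a polynomial of degree at most $d$, and so it equals its asymptotic expansion. For $f=1$ it is a constant. Setting $\beta=0$ and using Lemma \ref{lem:leading}, we find that the constant is $\chi_\lambda(1^k)/k!=1/h_\lambda$.
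\end{proof}

\subsection{Morse potentials}

\begin{prop}\label{prop:B}
For any potential $\Phi_c$, the expansions $\widehat B_{\vec\mu}$ exist and form a semiclassical family.
\end{prop}

\begin{proof}
After a change of coordinates in $SL_2$, the points $\xi_i$ have distinct $x$-coordinates. Let $K\subset\CM_k(0)$ be the compact fibre over the $0$-cycle $\sum k_i\xi_i$. Block sums identify a neighbourhood $U$ of $K$ in $\CM_k$ with an open set in the fibre product of the $\CM_{k_i}$ over the $\eps$-line. On the $i$th factor we use the coordinates of Notation \ref{nn:morse}. Then
\[
\Phi_c=\sum_ik_iu_i+\sum_i\delta_i\tr X_iY_i+V,\qquad V=V_3+V_4+\cdots,
\]
where $V_d$ is an $\iota$-invariant polynomial function of degree $d$ on the product. Indeed, there are three contributions to $V$. The higher Taylor terms of $W_c$ have degree at least $3$. A word involving off-diagonal blocks contains at least two of them, and each has degree at least $2$. The terms of $\Phi_c-\tr W_c$ are divisible by $\eps^2$.

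We apply Laplace's method, with $\beta$ in a fixed small disc. By Notation \ref{nn:morse}, the part of $\Gamma_\eps(\mu,\gamma)$ outside $U$ contributes an amount which is exponentially small relative to \eqref{eq:normalization}. Shrink $U$ so that the thimbles are linear on it. By the locality of Nakajima's construction, the relative class of the cycle in $U$ is that of the product of the cycles of the quadratic model. Now dilate by $\sqrt{|\hbar|}$ and expand $e^{V/\hbar}$. This gives an asymptotic expansion which is uniform in $\beta$. By Cauchy's estimates it may be expanded in $\beta$ term by term. Hence
\begin{equation}\label{eq:laplace}
\widehat B_{\vec\mu}=\Big(\bigotimes_iI_{\mu^i}\Big)\big(e^{V/\hbar}\big),
\end{equation}
where $\hbar$ is replaced by $\hbar/\delta_i$ in the functional $I_{\mu^i}$. Condition (1) now follows from Lemma \ref{lem:leading}.

By Lemma \ref{lem:thimbles}, equation \eqref{eq:laplace} has the form required in condition (2), with
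\[
Q_{\vec\lambda}=\eps\sum_i\delta_i\kappa'_{\lambda^i}+\hbar\log\big\langle e^{V/\hbar}\big\rangle_{\vec\lambda}
=\eps\sum_i\delta_i\kappa'_{\lambda^i}+\sum_{m\ge1}\ \sum_{d_1,\dots,d_m\ge3}\frac{\hbar^{1-m}}{m!}\,\big\langle V_{d_1};\dots;V_{d_m}\big\rangle_{\vec\lambda}.
\]
The last bracket is a joint cumulant. It is a homogeneous polynomial in $\eps$ and $\hbar$ of degree $\sum d_l$. For fixed $\eps\neq0$, it is a sum over connected Feynman graphs at a non-degenerate critical point, so it is $O(\hbar^{m-1})$. Hence the polynomial is divisible by $\hbar^{m-1}$. The quotient has even degree $\sum d_l-2(m-1)\ge m+2$, which is at least $4$. So the sum converges in $(\eps,\hbar)^2\,\C[[\eps,\hbar]]$.
\end{proof}

\section{Proof of the mirror theorem}\label{sec:proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Fix $k$ and a potential $\Phi_c$. The coefficient of $\eps^{k-n+N}$ in $A(\mu,\gamma)-B(\mu,\gamma)$ is multilinear in the $\gamma_j$. Since $W_c-W$ has lower weight than $W$, the periods $\gamma\mapsto[\phi_\alpha]_{m,\gamma}$ are a basis of the dual of $\mathbb H_\hbar$ for all $c$ and $\hbar$. So this coefficient can be written uniquely as
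\begin{equation}\label{eq:D}
\hbar^{n-k}\sum_{\alpha_1,\dots,\alpha_n}D^N_{\mu,\alpha}(c,\hbar)\prod_{j=1}^n[\phi_{\alpha_j}]_{\mu_j,\gamma_j},
\end{equation}
where the $D^N_{\mu,\alpha}$ are holomorphic functions on $\C^2\times\C^*$. If $A\ne B$, let $N$ be the least integer for which one of these functions is non-zero.

For generic $c$, the coefficient of $\beta^{k-n+N}$ in $\widehat A_{\vec\mu}-\widehat B_{\vec\mu}$ is the expansion of
\begin{equation}\label{eq:Dasym}
\hbar^N\sum_\alpha D^N_{\mu,\alpha}(c,\hbar)\prod_j\big(\phi_{\alpha_j}(\xi_{i_j})+O(\hbar)\big).
\end{equation}
The matrix $(\phi_\alpha(\xi_i))$ is invertible, and finitely many of our sectors cover all directions. So a bound on \eqref{eq:Dasym} for all colourings gives a bound on $D^N_{\mu,\alpha}$ in a punctured neighbourhood of $\hbar=0$.

\medskip
{\bf Step 1. The integer $N$ is even and at least $2$.} Otherwise the expansion of \eqref{eq:Dasym} vanishes, by condition (1) of Definition \ref{def:semiclassical} and Propositions \ref{prop:A} and \ref{prop:B}. Then $D^N_{\mu,\alpha}$ vanishes to infinite order at $\hbar=0$ for generic $c$. So it is identically zero, a contradiction.

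\medskip
{\bf Step 2. The functions $D^N_{\mu,\alpha}$ have at most a simple pole at $\hbar=0$.} Fix a generic $c$ and a tuple $\vec k$, and let $S=\prod_iS_{k_i}$. The conjugacy classes of $S$ are indexed by the tuples $\vec\mu$. For $\sigma$ of type $\vec\mu$ put $|\sigma|=k-n$. This is the least number of transpositions with product $\sigma$, so $|\sigma\sigma'|\le|\sigma|+|\sigma'|$. Consider the central elements
\[
\mathbf A=\sum_{\sigma\in S}\widehat A_{\mathrm{type}(\sigma)}\,\sigma,\qquad\mathbf B=\sum_{\sigma\in S}\widehat B_{\mathrm{type}(\sigma)}\,\sigma
\]
of $\C S[[\beta,\hbar]]$. The elements $h_{\vec\lambda}^{-1}\sum_\sigma\chi_{\vec\lambda}(\sigma)\sigma$ are the primitive central idempotents. So condition (2) shows that $\mathbf E=\mathbf A\mathbf B^{-1}-1$ satisfies
\begin{equation}\label{eq:log}
\log(1+\mathbf E)\in\hbar^{-1}\,\C S[[\eps,\hbar]] .
\end{equation}

Say that the monomial $\beta^j\hbar^l\sigma$ has \emph{order} $j-|\sigma|$. The order of a product is at least the sum of the orders. By condition (1), all terms of $\mathbf B$, and hence of $\mathbf B^{-1}$, have order at least $0$. The part of $\mathbf B$ of order $0$ is
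\[
\sum_\sigma\beta^{|\sigma|}\big(b_{\mathrm{type}(\sigma)}+O(\hbar)\big)\sigma .
\]
By the choice of $N$, all terms of $\mathbf A-\mathbf B$, and hence of $\mathbf E$, have order at least $N$. As $N>0$, the series $\mathbf E$ and $\log(1+\mathbf E)$ have the same part of order $N$. By \eqref{eq:log} this part has the form
\[
\sum_\sigma\beta^{|\sigma|+N}\,O\big(\hbar^{|\sigma|+N-1}\big)\,\sigma .
\]
Only $\sigma=1$ can contribute the power $\hbar^{N-1}$ here. Let $e(\vec k)$ be the coefficient of that term. Since $\mathbf A-\mathbf B=\mathbf E\mathbf B$, the expression \eqref{eq:Dasym} equals $e(\vec k)\,b_\mu\,\hbar^{N-1}+O(\hbar^N)$. Therefore $D^N_{\mu,\alpha}=O(\hbar^{-1})$, and
\begin{equation}\label{eq:residue}
\sum_\alpha\operatorname*{Res}_{\hbar=0}D^N_{\mu,\alpha}\ \prod_j\phi_{\alpha_j}(\xi_{i_j})=e(\vec k)\,b_\mu .
\end{equation}

\medskip
{\bf Step 3. Symmetries.} Let $\mathsf g=\mathrm{diag}(\mathsf g_1,\mathsf g_2)$ multiply $W$ by a constant $\chi$, and suppose that each $\phi_\alpha$ is an eigenfunction of $\mathsf g$. Let $\mathsf g$ act by
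\[
(X,Y,\eps,\hbar,c_i)\longmapsto\big(\mathsf g_1X,\ \mathsf g_2Y,\ \det(\mathsf g)\,\eps,\ \chi\hbar,\ \chi\mathsf g_i^{-1}c_i\big),
\]
and suppose that it multiplies $\Phi_c$ by $\chi$. Then it multiplies $B$ by $(\det\mathsf g/\chi)^k$, by a change of variables.

The same is true of $A$. It is enough to check this for generic $c$, with the cycles taken to be thimbles. The action multiplies $u_i$ by $\chi$ and $\delta_i$ by $\chi/\det\mathsf g$. In the basis $\tilde e_i$ it preserves $R(\hbar z)$ and the components of $\Pi^c_\gamma(\hbar/m)$. By \eqref{eq:givental}, the classes $\Omega^c_{g,n}$ in this basis are homogeneous of degree $2g-2+n$ in the $\delta_i$. Since $\beta$ is multiplied by $\det\mathsf g/\chi$, the claim follows from \eqref{eq:A}.

The weighted scalings always satisfy our hypotheses. So a monomial $c_1^{l_1}c_2^{l_2}\hbar^{-m}$ can occur in the Laurent series of $D^N_{\mu,\alpha}$ only if
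\begin{equation}\label{eq:weight}
m=\sum_j\wt\phi_{\alpha_j}+N(q_1+q_2)+l_1(1-q_1)+l_2(1-q_2).
\end{equation}
In particular $m\ge1$. With Step 2 we conclude that $m=1$. Thus
\begin{equation}\label{eq:m=1}
D^N_{\mu,\alpha}=d_{\mu,\alpha}(c)/\hbar,\qquad l_1+l_2\le1,\qquad N(q_1+q_2)\le1,
\end{equation}
where $d_{\mu,\alpha}$ is a polynomial. The second inequality uses $q_i\le\frac12$.

\medskip
{\bf Step 4. Invertible polynomials.} Suppose that $W$ is invertible and the $\phi_\alpha$ are monomials, and take $\Phi_c=\tr W_c$. Let $e_1\in\{(r,0),(r,1)\}$ and $e_2\in\{(0,s),(1,s)\}$ be the exponent vectors of $W$. Step 3 now applies to every $\mathsf g$ with $\mathsf g^{e_1}=\mathsf g^{e_2}$. The character group of this group is $\Z^2/\Z(e_1-e_2)$.

Let $\mathbf v$ be the sum of $(N,N)$ and the exponent vectors of the $\phi_{\alpha_j}$. By Step 1, both coordinates of $\mathbf v$ are at least $2$. If $c_1^{l_1}c_2^{l_2}\hbar^{-1}$ occurs in $D^N_{\mu,\alpha}$, then comparing characters in \eqref{eq:D} gives
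\[
\mathbf v=(1-l_1-l_2)\,e_2+(l_1,l_2)+p\,(e_1-e_2)
\]
for some $p\in\Z$. The first coordinate of $e_1-e_2$ is positive and the second is negative. By \eqref{eq:m=1}, the sum of the first two terms is $e_2$, $(1,0)$ or $(0,1)$. The first coordinate of this sum is at most $1$, so $p\ge1$. But then the second coordinate of $\mathbf v$ is at most $1$, a contradiction. Hence $A=B$.

\medskip
{\bf Step 5. The general case.} Start with $\Phi_c=\tr W_c$. If $A\ne B$, consider the symmetric polynomial
\[
f=\sum_\alpha d_{(1^k),\alpha}(c)\prod_{j=1}^k\phi_{\alpha_j}(x_j,y_j).
\]
By \eqref{eq:weight}, it has weight $1-N(q_1+q_2)$. By \eqref{eq:residue}, its value at $\sum k_i\xi_i$ is $e(\vec k)$. Lift $f$ to a polynomial function $\tilde f$ on $\CM_k$ of the same weight, and average it under $\iota$. As $N$ is even, $\Phi_c+\eps^N\tilde f$ is again a potential.

By \eqref{eq:laplace} and Lemma \ref{lem:leading}, this change of potential does not affect the terms of $\mathbf B$ of order less than $N$. It adds $e(\vec k)\,b_\mu\,\hbar^{N-1}+O(\hbar^N)$ to the coefficient of $\beta^{k-n+N}$ in $\widehat B_{\vec\mu}$. So for the new potential, and every $N'\le N$, the functions $D^{N'}_{\mu,\alpha}$ have no pole at $\hbar=0$. By \eqref{eq:m=1}, applied to the new potential, either $A=B$ or the new value of $N$ is larger. Since $N(q_1+q_2)\le1$, we reach $A=B$ after finitely many steps. The theorem follows on setting $c=0$ and $\hbar=1$.
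\end{proof}

\section{Consequences and examples}

\begin{proof}[Proof of Theorem \ref{thm:fermat}]
The genus zero part of $c^r$ is Saito's structure for $-x^r$, where the twist $a$ corresponds to $x^a$ and the pairing is $\delta_{a+a',r-2}$ \cite{JKV,PPZ}. The sign of $x^r$ is fixed by the four-point invariant $\langle1,1,r-2,r-2\rangle=1/r$. Saito's structure for a sum in disjoint variables is the tensor product. Hence $\Omega_{g,n}=(-rs)^{g-1}c^r_g\,c^s_g$ is a Saito--Givental theory of $W=-x^r-y^s$ with the good basis $x^ay^b$. For $\gamma=\Xi_{r-2-a,s-2-b}$, rescaling $x$ and $y$ gives
\[
\Pi_\gamma(1/m)=\frac{-rs}{2\pi\ii}\;m^{\frac{a+1}r+\frac{b+1}s-1}\,x^ay^b .
\]
Substituting in \eqref{eq:main} gives the result.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:main}]
The map $\gamma\mapsto\Pi_\gamma(1/m)$ is an isomorphism onto $\Jac(W)$. By M\"obius inversion over set partitions, each sum over $g$ is therefore a polynomial in the integrals \eqref{eq:main}, divided by their leading powers of $\eps$. For fixed $g$, the integral over $\Mb_{g,n}$ is a polynomial in $\mu$ of degree at most $3g-3+n$, so finitely many values determine it. By homogeneity of $\Omega$, different classes $\lambda_i$ contribute to different degrees in $\mu$. This proves the first claim.

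The integrals are entire by Lemma \ref{lem:transport}. The algebraic de Rham cohomology of the generic fibre of $\CM_k$, twisted by $e^\Phi$, has finite dimension over $\C(\eps)$. So the derivatives of $e^\Phi\omega^k$ under the Gauss--Manin connection satisfy a linear relation, and integrating it gives a differential equation. Solutions of linear differential equations over $\C(\eps)$ form a $\C(\eps)$-algebra, which gives the second claim.
\end{proof}

For one marking the formula is particularly simple. Let $\langle f\rangle_k$ be the average of $f$ over $Z_k(\eps)$ with respect to $(\omega^\circ)^{k-1}$. For $\eps\ne0$ the variety $\CM_k^\circ(\eps)$ is affine and its top cohomology has rank one. So on polynomial functions $\langle\,\cdot\,\rangle_k$ is the only linear functional which vanishes on Poisson brackets and sends $1$ to $1$. Theorem \ref{thm:fermat} and Lemma \ref{lem:volume} give the following.

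\begin{cor}\label{cor:onepoint}
For all $k\ge1$,
\[
k^{\frac{a+1}r+\frac{b+1}s}\sum_{g\ge0}(-rs\,\eps^2)^g\int_{\Mb_{g,1}}\frac{\Lambda_g(1)\,c^r_g(a)\,c^s_g(b)}{1-k\psi}
=\int_{\Xi_{r-2-a,\,s-2-b}}\Big\langle e^{-\tr(x+X)^r-\tr(y+Y)^s}\Big\rangle_k\,dx\wedge dy .
\]
\end{cor}

\begin{ex}
A function of degree $d$ in $X$ and $d'$ in $Y$ has average zero unless $d=d'$, in which case the average is a multiple of $\eps^d$. The case $r=s=2$, together with the formula for Hurwitz numbers with one part \cite{ELSV}, gives
\[
\sum_{l\ge0}\frac{\big\langle(\tr X^2\,\tr Y^2)^l\big\rangle_k}{(l!)^2}=\Big(\frac{\sin k\eps}{k\eps}\Big)^{k-1}.
\]
In genus one, with $a=b=0$, Corollary \ref{cor:onepoint} then returns the expected value $(r-1)(s-1)(k-1)/24$.

In genus two take $r,s\ge4$ and $a=b=2$. The integral over $\Mb_{2,1}$ is a quadratic polynomial $P(k)$, and $P(1)=0$. For $k=2,3$ we have $\tr X^4=\frac12(\tr X^2)^2$ on $\CM_k^\circ$. After one integration by parts, the part of $e^{-\tr(x+X)^r}$ of degree four in $X$ becomes
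\[
\frac{r(r-1)(r-3)}{48}\Big(\frac{6(r-1)}k-r+2\Big)(\tr X^2)^2\,x^{r-4}e^{-kx^r}.
\]
This gives $P(2)$ and $P(3)$, and hence the leading coefficient of $P$:
\[
\int_{\Mb_{2,1}}\psi^2\,c^r_2(2)\,c^s_2(2)=\frac{(r-1)(r-3)(s-1)(s-3)(2rs+2r+2s-1)}{17280\,rs}.
\]
For $s=2$ and $b=0$ the polynomial $P$ is cubic and also vanishes at $k=0$. The same calculation gives
\[
\int_{\Mb_{2,1}}\psi^3\,c^r_2(2)=\frac{(r-1)(r-3)(2r+1)}{5760\,r},
\]
in agreement with \cite{BH}.
\end{ex}

\end{document}
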